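\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\begin{document}

\title[Non-uniqueness for MKG and Yang-Mills]{\bf Failure of unconditional uniqueness in energy space for the Maxwell-Klein-Gordon and Yang-Mills systems in dimensions $n\ge 5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge5$ the Maxwell-Klein-Gordon system in temporal gauge has compactly supported data of arbitrarily small energy with a continuum of global solutions in the natural energy class. These solutions conserve energy and are strong limits of smooth solutions, and no two of them are gauge equivalent. The same holds for the Yang-Mills equations. For Maxwell-Klein-Gordon in any dimension $n\ge3$, uniqueness fails in all Sobolev spaces below the scaling regularity.
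\end{abstract}
\maketitle
\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext{\hspace{-1.5em}{\it Mathematics Subject Classification:} 35A02, 35L70, 35Q61, 70S15}

\section{Introduction and main results}
\noindent We study the Maxwell-Klein-Gordon system
\begin{align}
\label{1.1}
\partial^{\mu}F_{\mu\nu}&=Im(\phi\overline{D_{\nu}\phi})\\
\label{1.2}
D^{\mu}D_{\mu}\phi&=0
\end{align}
on $\R^{1+n}$, $n\ge3$, with signature $(-,+,\dots,+)$. The unknowns are a complex field $\phi$ and real potentials $A_0,\dots,A_n$, and
$$F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu\,,\qquad D_\mu=\partial_\mu-iA_\mu\,.$$
Repeated Greek indices are summed from $0$ to $n$, Latin ones from $1$ to $n$. Smooth solutions conserve the energy
$$E(t)=\frac12\int_{\R^n}\Big(\sum_{\mu<\nu}F_{\mu\nu}^2+\sum_{\mu}|D_\mu\phi|^2\Big)dx\,.$$
Two solutions are gauge equivalent if they are related by $\phi\to e^{i\theta}\phi$, $A_\mu\to A_\mu+\partial_\mu\theta$ with a real function $\theta$. We impose the temporal gauge $A_0=0$ and prescribe
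\begin{equation}
\label{1.3}
\phi(0)=\phi_0\,,\quad\partial_t\phi(0)=\phi_1\,,\quad A_j(0)=a_j\,,\quad\partial_tA_j(0)=a_j'\,,
\end{equation}
subject to the Gauss law $\partial^ja_j'=-Im(\phi_0\overline{\phi_1})$. By a solution we mean a pair with $A,\phi,D_\mu\phi\in L^2_{loc}$ which satisfies (\ref{1.1}),(\ref{1.2}) in the sense of distributions. All products are then ordinary products of functions. Uniqueness in $H^s$ is called unconditional if it holds in the natural solution space
\begin{equation}
\label{1.4}
\phi\,,\,A_j\in C^0(I,H^s(\R^n))\cap C^1(I,H^{s-1}(\R^n))\,.
\end{equation}
The scaling $(\phi,A)\to\lambda(\phi,A)(\lambda t,\lambda x)$ leaves the norm of $\dot H^{s_c}$ invariant, where
$$s_c=\frac n2-1\,.$$
The energy space $s=1$ is thus subcritical for $n=3$, critical for $n=4$ and supercritical for $n\ge5$.

For $n=3$, Klainerman and Machedon \cite{KM} constructed global finite energy solutions. Their unconditional uniqueness is due to Masmoudi and Nakanishi \cite{MN} in Coulomb gauge, to Selberg and Tesfahun \cite{ST} in Lorenz gauge, and to Pecher \cite{P} in temporal gauge. For the first two gauges Pecher \cite{P1} later reached $s>0.914$ and $s>0.907$. With uniqueness in a smaller space, Machedon and Sterbenz \cite{MS} proved local well-posedness for small data and all $s>\frac12$. For $n=4$, global well-posedness in energy space was proven by Krieger, Sterbenz and Tataru \cite{KST} for small data, and by Oh and Tataru \cite{OT} and Krieger and L\"uhrmann \cite{KL} in general. For $n\ge6$, Rodnianski and Tao \cite{RT} obtained global regularity for data small in $\dot H^{s_c}$.

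These results leave open whether finite energy data determine the solution when $n\ge5$, and whether uniqueness in (\ref{1.4}) ever fails. Non-uniqueness is known for supercritical wave maps \cite{G},\cite{W}, and for very weak solutions of semilinear wave equations, whose nonlinearity is defined in negative Sobolev spaces \cite{QZ}. We know of no earlier example for (\ref{1.1}),(\ref{1.2}), apart from the gauge freedom. We show that uniqueness fails in the entire supercritical range.

\begin{theorem}
\label{Theorem1}
Let $n\ge3$. There are a compactly supported divergence-free vector field $a$, smooth outside the origin and with $|a(x)|\lesssim|x|^{-1}$, and a number $c_0>0$ such that (\ref{1.1}),(\ref{1.2}) in temporal gauge has global solutions $(\phi^c,A^c)$, $0\le c\le c_0$, with the common data
$$\phi(0)=\partial_t\phi(0)=0\,,\qquad A(0)=a\,,\qquad\partial_tA(0)=0$$
and the following properties.\\
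1. They belong to (\ref{1.4}) with $I=\R$ for every $s<s_c$. The difference of any two of them also belongs to (\ref{1.4}) with $s=1$.\\
2. If $c\ne c'$, the corresponding solutions are not gauge equivalent on $[0,T]\times\R^n$ for any $T>0$.\\
3. Each of them is the limit of a sequence of smooth solutions on $[0,\infty)\times\R^n$ in temporal gauge with data in $C_0^\infty$. The convergence holds in the norm of (\ref{1.4}) for every $I=[0,T]$ and every $s<s_c$.\\
4. If $n\ge5$, their energy is finite and constant in time.

In particular, unconditional uniqueness fails in energy space for all $n\ge5$, and in $H^s(\R^3)$ for all $s<\frac12$.
\end{theorem}

By scaling, $a$ can be made arbitrarily small in $H^s$ for any given $s<s_c$. Such data occur near all smooth data.

\begin{Cor}
\label{Cor1}
Let $n\ge5$. All data (\ref{1.3}) in $\bigcap_kH^k$ which satisfy the Gauss law are limits in $H^1\times L^2$ of data for which there is, on some time interval, a continuum of pairwise gauge inequivalent energy conserving solutions in (\ref{1.4}) with $s=1$.
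\end{Cor}

The method also applies to the Yang-Mills equations
\begin{equation}
\label{1.5}
\partial^\mu\mathbb F_{\mu\nu}+[\mathbb A^\mu,\mathbb F_{\mu\nu}]=0\,,\qquad\mathbb F_{\mu\nu}=\partial_\mu\mathbb A_\nu-\partial_\nu\mathbb A_\mu+[\mathbb A_\mu,\mathbb A_\nu]\,.
\end{equation}
Here $\mathbb A_\mu$ takes values in the Lie algebra $\mathfrak g$ of a compact group, equipped with an invariant inner product. If $\mathfrak g$ is not abelian, it contains nonzero elements $E_1,E_2,E_3$ with $[E_1,E_2]=E_3$, $[E_2,E_3]=E_1$, $[E_3,E_1]=E_2$.

\begin{theorem}
\label{Theorem2}
Let $n\ge5$ and let $\mathfrak g$ be non-abelian. There are a vector field $a$ as in Theorem \ref{Theorem1} and global solutions $\mathbb A^c$, $0\le c\le c_0$, of (\ref{1.5}) with $\mathbb A^c_0=0$, $\mathbb A^c_j(0)=a_jE_1$ and $\partial_t\mathbb A^c_j(0)=0$, for which the statements 1.-4. hold.
\end{theorem}

\noindent{\bf Remarks:} 1. The solutions in both theorems satisfy the temporal, Coulomb and Lorenz gauge conditions at the same time. By statements 3 and 4, neither energy conservation nor approximability by smooth solutions selects one of them.\\
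2. In energy space the restriction $n\ge5$ in Theorem \ref{Theorem1} is necessary. For $n=3$ uniqueness holds by \cite{P}, and for $n=4$ the continuous dependence on the data in \cite{OT} rules out statements 2 and 3 together. We make no claim about unconditional uniqueness for $s\ge s_c$ or about smooth data.
\medskip

The solution with $c=0$ is a free Maxwell wave with $\phi^0=0$. It focuses at the origin at time $t=0$, and it is invariant near that point under a discrete group of dilations. The potential $|A^0|^2$ in the equation for $\phi$ oscillates in time and amplifies $\phi$ by parametric resonance. Infinitely many oscillations take place as $t\downarrow0$, so a nonzero scalar field can emerge from zero data.

To deduce non-uniqueness from the instability of a self-similar solution is an idea of Jia and \v Sver\'ak \cite{JS}, see also \cite{ABC}. Oscillating coefficients were used to destroy uniqueness for linear hyperbolic equations by Colombini, Jannelli and Spagnolo \cite{CJS}. Colombini, Petkov and Rauch \cite{CPR} constructed nonnegative localized time-periodic potentials with exponentially growing solutions. Our potential cannot be chosen freely, since it has to be the square of a solution of Maxwell's equations. We prove its instability by a Birman-Schwinger argument. The Birman-Schwinger operator turns out to be complex symmetric, and as in Takagi's factorization a lower bound for its norm then produces an eigenvalue. One explicit test function gives this bound.

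We write $r=|x|$, $\Box=\partial_t^2-\Delta$, $u[t]=(u(t),\partial_tu(t))$ and $\cH^s=H^s\times H^{s-1}$. The Bessel potential spaces are denoted by $H^{s,p}$. The function $\chi\in C_0^\infty(\R^n)$ is radial, equals $1$ for $r\le3$ and vanishes for $r\ge4$. Scale invariant norms are defined by
$$\cD_t(u_0,u_1)=\big(t\,u_0(t\,\cdot),\,t^2u_1(t\,\cdot)\big)\,,\qquad\|u[t]\|_{s,t}=\|\cD_tu[t]\|_{\cH^s}\,.$$
We use the fractional Leibniz rule \cite{GO}: for $\sigma\ge0$ and exponents in $(1,\infty)$ with $\frac1p=\frac1{p_1}+\frac1{q_1}=\frac1{p_2}+\frac1{q_2}$,
$$\|fg\|_{H^{\sigma,p}}\lesssim\|f\|_{H^{\sigma,p_1}}\|g\|_{L^{q_1}}+\|f\|_{L^{p_2}}\|g\|_{H^{\sigma,q_2}}\,.$$
We also use the Sobolev multiplication rule $H^{s_1}\cdot H^{s_2}\subset H^{s_1+s_2-\frac n2}$ for $s_1,s_2<\frac n2$ and $s_1+s_2>0$.

\section{Preparations and reformulation of the problem}
The two systems are treated in parallel as cases (MKG) and (YM). Put
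$$e(x)=(-x_2,x_1,0,\dots,0)\,,\qquad e'(x)=(0,0,-x_4,x_3,0,\dots,0)\,.$$
In case (MKG) let $G=O(2)$ act on $(x_1,x_2)$. In case (YM) let $G=O(2)\times O(2)$ act on $(x_1,x_2)$ and $(x_3,x_4)$. A vector field $A$ is of {\it type I} if $A=fe$ with a $G$-invariant function $f$. We call $u$ of {\it type II} if it is a $G$-invariant function in case (MKG), and if $u=ge'$ with $G$-invariant $g$ in case (YM).

Each type is the set of fixed points of an action of $G$. For example, type I means $A(Rx)=\pm RA(x)$, where the sign is the determinant of $R$ on the $(x_1,x_2)$-plane. Both types are therefore preserved by radial Fourier multipliers, by dilations and by multiplication with $G$-invariant functions.

\begin{lemma}
\label{Lemma1}
Let $A$ of type I and $u$ of type II be real and solve
\begin{equation}
\label{2.1}
\Box u+|A|^2u=0\,,\qquad\Box A+|u|^2A=0\,.
\end{equation}
Assume $A,u,\nabla_{t,x}u,|A|u\in L^2_{loc}$, and in case (YM) also $\nabla_{t,x}A\in L^2_{loc}$. Then $(\phi,A)=(u,A)$ solves (\ref{1.1}),(\ref{1.2}), respectively $\mathbb A_j=A_jE_1+u_jE_2$ solves (\ref{1.5}), in temporal gauge. The function $|\partial_tu|$ is a gauge invariant of this solution.
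\end{lemma}
\begin{proof}
Fields of type I are divergence-free, and $A\cdot\nabla u=0$. In case (MKG) this gives
$$D^\mu D_\mu\phi=-\Box u-|A|^2u\,,\quad\partial^\mu F_{\mu j}=-\Box A_j\,,\quad Im(\phi\overline{D_j\phi})=u^2A_j\,,$$
and both sides of (\ref{1.1}) vanish for $\nu=0$. Moreover $|\partial_tu|=|D_0\phi|$.

In case (YM) we also have $div\,u=0$ and $u\cdot\nabla A=0$. Since $A$ and $u$ have no nonzero component in common, $A\cdot u=A\cdot\partial_\nu u=u\cdot\partial_\nu A=0$. Set $u_0=0$. The $E_1$- and $E_2$-components of the left hand side of (\ref{1.5}) are $-\Box A_\nu-|u|^2A_\nu$ and $-\Box u_\nu-|A|^2u_\nu$. The $E_3$-component is
$$2A\cdot\nabla u_\nu-2u\cdot\nabla A_\nu-A\cdot\partial_\nu u+u\cdot\partial_\nu A=0\,.$$
Finally $|E_2|^2|\partial_tu|^2=|\mathbb F_{03}|^2+|\mathbb F_{04}|^2$.
\end{proof}

Next we define the free waves which drive the instability. Let $m(\tau)=|S^{n-2}|\,\tau(1-\tau^2)^{\frac{n-3}2}$ for $|\tau|<1$ and $m(\tau)=0$ otherwise. This function is odd and of bounded variation, and for bounded $h$
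\begin{equation}
\label{2.2}
\int_{S^{n-1}}e(\theta)h(\theta\cdot x)\,d\theta=\frac{e(x)}r\int h(r\tau)m(\tau)\,d\tau\,.
\end{equation}
For an amplitude $\kappa>0$ consider the standing wave
$$B^\infty(t,x)=\kappa\int_{S^{n-1}}e(\theta)\sin(t+\theta\cdot x)\,d\theta=\kappa\,U(x)\cos t\,,$$
where $U(x)=(2\pi)^{\frac n2}r^{-\frac n2}J_{\frac n2}(r)\,e(x)$. The asymptotics of the Bessel function give, with a constant $C_n>0$,
\begin{equation}
\label{2.3}
|U(x)|^2=C_n\frac{|e(x)|^2}{r^{n+1}}\Big(\sin^2\big(r-\tfrac{(n-1)\pi}4\big)+O(r^{-1})\Big)\qquad(r\to\infty)\,.
\end{equation}
Its discretely self-similar counterpart depends on a second parameter $\Omega\ge1$:
$$B^\Omega(t,x)=\kappa\,\partial_t\int_{S^{n-1}}e(\theta)h_\Omega(t+\theta\cdot x)\,d\theta\,,\qquad h_\Omega(y)=-\cos\Big(\Omega\log\frac{|y|}\Omega\Big)\,.$$
We set
$$W^\infty=|B^\infty|^2\,,\qquad W^\Omega=|B^\Omega|^2\,,\qquad\rho=\exp(2\pi/\Omega)\,,$$
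$$a=\chi B^\Omega(0)\,,\qquad A^0(t)=\cos(t|\nabla|)\,a\,.$$

\begin{lemma}
\label{Lemma2}
1. $B^\Omega$ is a free wave of type I, and $\rho B^\Omega(\rho t,\rho x)=B^\Omega(t,x)$.\\
2. $|B^\Omega|\le C\kappa\min(r^{-1},\Omega|t|^{-1})$, where $C$ depends only on $n$.\\
3. As $\Omega\to\infty$, $W^\Omega(\Omega+t,x)\to W^\infty(t,x)$ uniformly on $[0,7]\times\R^n$.\\
4. $a$ is smooth outside the origin, and $A^0=B^\Omega$ for $r+|t|<3$. We have $A^0[\cdot]\in C^0(\R,\cH^s)$ for all $s<s_c$, and
\begin{equation}
\label{2.4}
\|A^0(t)\|_{H^{\sigma,p}}\lesssim t^{-(n-1)(\frac12-\frac1p)}\qquad\mbox{for }t>0\,,\ 2\le p<\infty\,,\ \sigma<\tfrac{n-3}2+\tfrac1p\,.
\end{equation}
The constant in (\ref{2.4}) may depend on $\kappa$ and $\Omega$.
\end{lemma}
\begin{proof}
$B^\Omega$ is a superposition of plane waves, and $h_\Omega(\rho y)=h_\Omega(y)$. By (\ref{2.2}) and an integration by parts in $\tau$,
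\begin{equation}
\label{2.5}
B^\Omega(t,x)=-\kappa\frac{e(x)}{r^2}\int h_\Omega(t+r\tau)\,dm(\tau)\,.
\end{equation}
This proves part 1 and the bound $C\kappa/r$. For $r\le|t|/2$ we use $|h_\Omega'(y)|\le\Omega/|y|$, and part 2 follows. Since $h_\Omega'(\Omega+y)\to\sin y$ locally uniformly, the convergence in part 3 holds on bounded sets. For large $r$ both potentials are $O(r^{-2})$ uniformly in $\Omega$.

As $h_\Omega$ and $dm$ are even, $B^\Omega$ is even in $t$, so that $\partial_tB^\Omega(0)=0$. Finite propagation speed gives $A^0=B^\Omega$ for $r+|t|<3$. By (\ref{2.5}), $B^\Omega(0,x)=Re(zr^{i\Omega})\,r^{-2}e(x)$ with a complex constant $z$. Hence the Fourier transform of $a$ is a symbol of order $1-n$. Let $P_N$, $N=1,2,4,\dots$, be the inhomogeneous Littlewood-Paley projections. Plancherel's theorem and the dispersive estimate for the wave equation give
$$\|P_NA^0(t)\|_{L^2}\lesssim N^{1-\frac n2}\,,\qquad\|P_NA^0(t)\|_{L^\infty}\lesssim N(1+N|t|)^{-\frac{n-1}2}\,.$$
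In particular $a\in H^s$ for $s<s_c$. By interpolation
$$\|P_NA^0(t)\|_{L^p}\lesssim N^{-\frac{n-3}2-\frac1p}\,t^{-(n-1)(\frac12-\frac1p)}\,,$$
and summation over $N$ yields (\ref{2.4}).
\end{proof}

For times away from zero we rely on the small data theory of the cubic wave equation, in the manner of Lindblad and Sogge \cite{LS}. Let $p_0=\frac{2(n+1)}{n-1}$ and $\sigma_0=\frac n2-\frac43$, and define
\begin{align*}
\|u\|_{\cS(I)}&=\|u\|_{L^{p_0}(I,H^{\sigma_0,p_0})}+\|u\|_{L^{n+1}(I\times\R^n)}+\|u\|_{L^3(I,L^6)}\,,\\
\|u[t]\|_{\cE}&=\|\langle\nabla\rangle^{\sigma_0}u[t]\|_{\dot H^{\frac12}\times\dot H^{-\frac12}}\,.
\end{align*}
The pairs $(p_0,p_0)$, $(n+1,n+1)$ and $(3,6)$ are wave admissible. They correspond to the regularities $\frac12$, $s_c$ and $\frac{n-1}3$, which all lie in $[\frac12,\sigma_0+\frac12]$. Strichartz' estimates \cite{GV},\cite{KT} therefore give, for $t_0\in I$,
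\begin{equation}
\label{2.6}
\|u\|_{\cS(I)}+\sup_{t\in I}\|u[t]\|_{\cE}\lesssim\|u[t_0]\|_{\cE}+\|\Box u\|_{L^{p_0'}(I,H^{\sigma_0,p_0'})}\,,
\end{equation}
and the last norm may be replaced by $\|(0,\Box u)\|_{L^1(I,\cE)}$. Since $\frac1{p_0'}=\frac1{p_0}+\frac2{n+1}$, the Leibniz rule gives
\begin{equation}
\label{2.7}
\|u_1u_2u_3\|_{L^{p_0'}(I,H^{\sigma_0,p_0'})}\lesssim\prod_{i=1}^3\|u_i\|_{\cS(I)}\,.
\end{equation}
Note that $\sigma_0=\frac{n-3}2+\frac16$ and $\frac1{p_0}\ge\frac14$. Thus (\ref{2.4}) implies
\begin{equation}
\label{2.8}
A^0\in\cS([\delta,\infty))\qquad\mbox{for every }\delta>0\,.
\end{equation}

\begin{lemma}
\label{Lemma3}
Let $I=[t_0,\infty)$ and let $\Phi=(u,A)\in\cS(I)$ solve (\ref{2.1}). For every free wave $\Psi$ with $\|\Psi\|_{\cS(I)}$ sufficiently small there is a solution $\Phi+\Psi+\Xi$ of (\ref{2.1}) with $\Xi[t_0]=0$, $\Xi[\cdot]\in C^0(I,\cE)$ and
$$\|\Xi\|_{\cS(I)}+\sup_{t\in I}\|\Xi[t]\|_{\cE}\lesssim\|\Psi\|_{\cS(I)}\,.$$
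The smallness condition and the constant depend on $\Phi$. The new solution is smooth if its data at $t_0$ are in $C_0^\infty$.
\end{lemma}
\begin{proof}
Write (\ref{2.1}) as $\Box\Phi=N(\Phi)$. We have to solve $\Box\Xi=N(\Phi+\Psi+\Xi)-N(\Phi)$. By (\ref{2.7}) the right hand side is bounded by
$$C\big(\|\Phi\|_{\cS}^2+\|\Psi+\Xi\|_{\cS}^2\big)\|\Psi+\Xi\|_{\cS}\,,$$
and differences are estimated in the same way. Split $I$ into finitely many intervals $[t_j,t_{j+1})$ on which $\|\Phi\|_{\cS}$ is small. On each of them (\ref{2.6}) and the contraction principle give a solution whose norms are at most $C(\|\Xi[t_j]\|_{\cE}+\|\Psi\|_{\cS(I)})$. We iterate over the intervals.

Solutions are unique in $\cS$ by the same estimates. Every higher Sobolev norm persists, because
$$\|N(\Phi)\|_{L^{p_0'}H^{k,p_0'}}\lesssim\|\Phi\|_{L^{n+1}_{t,x}}^2\|\Phi\|_{L^{p_0}H^{k,p_0}}$$
for all $k$.
\end{proof}
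The iteration in this proof preserves the types of $u$ and $A$ and respects the finite speed of propagation.

The central point of the paper is the following linear result, which is proven in Section 3.

\begin{prop}
\label{Prop.1}
There is $\kappa>0$ with the following property. For every $\beta_0$ there are $\Omega\ge1$, $\beta>\beta_0$ and a real solution $w$ of type II of
\begin{equation}
\label{2.9}
\Box w+W^\Omega w=0\qquad(t>0)\,,
\end{equation}
which is supported in $\{r\le t\}$ and satisfies $w[\cdot]\in C^0((0,\infty),\cH^1)$ and
\begin{equation}
\label{2.10}
\|w[t]\|_{1,t}\lesssim t^\beta\,,\qquad\ell:=\limsup_{t\downarrow0}\,t^{-\beta}\|t^2(\partial_tw)(t,t\,\cdot)\|_{L^2}>0\,.
\end{equation}
Moreover every $\cH^1$-solution $v$ of (\ref{2.9}) of type II satisfies
\begin{equation}
\label{2.11}
\|v[t]\|_{1,t}\lesssim(t/t')^{\beta+1}\|v[t']\|_{1,t'}\qquad(0<t'\le t)\,.
\end{equation}
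\end{prop}

In Section 4 we turn $w$ into solutions of the nonlinear system.

\begin{prop}
\label{Prop.2}
Let $\beta_0$ be sufficiently large depending on $n$, and take $\kappa,\Omega,\beta,\ell$ from Prop. \ref{Prop.1}. There is $c_0>0$ such that for $0\le c\le c_0$ the system (\ref{2.1}) has a real solution $\Phi^c=(u^c,A^0+\alpha^c)$ on $\R^{1+n}$, with $u^c$ of type II and $\alpha^c$ of type I, and the following holds.\\
1. $u^c$ and $\alpha^c$ are supported in $\{r\le t\}$ and vanish for $c=0$. We have $(u^c,\alpha^c)[\cdot]\in C^0(\R,\cH^1\cap\cH^{s_c})$ and $|A^0+\alpha^c|u^c\in L^2_{loc}$.\\
2. $\limsup_{t\downarrow0}t^{-\beta}\|t^2(\partial_tu^c)(t,t\,\cdot)\|_{L^2}=c\,\ell$.\\
3. There is a sequence of smooth real solutions of (\ref{2.1}) on $[0,\infty)\times\R^n$, of the same types and with data in $C_0^\infty$, which converges to $\Phi^c$ in $C^0([0,T],\cH^s)$ for all $T>0$ and $s<s_c$.
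\end{prop}

\begin{proof}[Proof of Theorems \ref{Theorem1} and \ref{Theorem2}]
By Lemma \ref{Lemma1} the $\Phi^c$ define solutions in temporal gauge, and so do the approximating smooth solutions. In case (YM) the extra hypothesis of that lemma holds because $s_c>1$. All $\Phi^c$ coincide with $(0,A^0)$ for $t\le0$, so they have the stated data.

Statement 1 follows from Lemma \ref{Lemma2} and part 1 of Prop. \ref{Prop.2}. By part 2 the gauge invariant function $|\partial_tu^c|$ on $[0,T]\times\R^n$ determines $c$, which is statement 2. Statement 3 is part 3.

Now let $n\ge5$. Then $1<\frac n4<s_c$, and the energy is a continuous functional on $\cH^{n/4}$, since $H^{n/4}\subset L^4$. The smooth approximations conserve it, so $\Phi^c$ does for $t\ge0$. For $t\le0$ the solution is a free wave.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor1}]
We first approximate the given data by smooth data which vanish near the origin. Multiply $\phi_0,\phi_1,a_j$ by $1-\chi(x/\epsilon)$. The change is $O(\epsilon^{\frac n2-1})$ in $\cH^1$. The right hand side of the Gauss law changes by a smooth function $g$, which is bounded uniformly in $\epsilon$ and supported in $\{r\le4\epsilon\}$. We restore the Gauss law by adding $\nabla\Delta^{-1}g$ to $a'$. This field lies in $\bigcap_kH^k$ and tends to zero in $L^2\cap L^\infty$.

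The new $a'$ is divergence-free for $r<3\epsilon$. There it equals $\partial^kH_{kj}$, where
$$H_{kj}(x)=\int_0^1\tau^{n-2}\big(x_ka_j'(\tau x)-x_ja_k'(\tau x)\big)\,d\tau=O(\epsilon)\,.$$
We subtract from $a_j'$ the field $\partial^k(\chi(2x/\epsilon)H_{kj})$, which is divergence-free and $O(\epsilon^{\frac n2})$ in $L^2$. All data now vanish for $r\le\epsilon$.

In temporal gauge the equations for $(A,F,\phi,D\phi)$ form a semilinear symmetric hyperbolic system. So these data have a smooth local solution, which vanishes for $r<\epsilon-t$. We add to it the rescaled solutions $\lambda(\phi^c,A^c)(\lambda t,\lambda x)$, which are supported in $\{r\le4/\lambda+t\}$ for $t\ge0$. For large $\lambda$ and small $t$ the supports are disjoint, so the sums are solutions with the required properties. The added data are $O(\lambda^{2-\frac n2})$ in $\cH^1$.
\end{proof}

\section{Proof of Prop. \ref{Prop.1}}
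In this section all function spaces consist of complex valued functions of type II. We begin with the time-periodic equation
\begin{equation}
\label{3.1}
\Box v+W^\infty v=0\,,\qquad W^\infty=2q\,(1+\cos2t)\,,\qquad q=\tfrac14\kappa^2|U|^2\,.
\end{equation}
The function $q$ is nonnegative, continuous and $G$-invariant, and it tends to zero at infinity. We look for a real solution
\begin{equation}
\label{3.2}
v=\sum_{k\ odd}\psi_k(x)\exp((\gamma+ik)t)\,,\qquad\psi_{-k}=\overline{\psi_k}\,,\qquad\gamma>0\,.
\end{equation}
On $\ell^2(\{1,3,5,\dots\},L^2)$ define
$$(\cL_\gamma\psi)_k=\big(-\Delta+(\gamma+ik)^2+2q\big)\psi_k+q\,\psi_{k+2}+q\,\psi_{k-2}\,,$$
where the last term is omitted for $k=1$. With $\iota f=(f,0,0,\dots)$, equation (\ref{3.1}) for (\ref{3.2}) becomes
\begin{equation}
\label{3.3}
\cL_\gamma\psi=-\iota\big(q\,\overline{\psi_1}\big)\,.
\end{equation}
{\bf Claim 1:} $\cL_\gamma$ is invertible. The operator
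$$K_\gamma f=q^{\frac12}\big(\cL_\gamma^{-1}\iota(q^{\frac12}f)\big)_1$$
on $L^2$ is compact, depends norm continuously on $\gamma>0$, and tends to zero in norm as $\gamma\to\infty$. It satisfies $\int K_\gamma f\cdot g\,dx=\int f\cdot K_\gamma g\,dx$.

The operator $\cL_\gamma$ is the sum of a bounded self-adjoint operator and the Fourier multiplier $|\xi|^2+(\gamma+ik)^2$. The modulus of this multiplier is comparable to $||\xi|^2-k^2|+k$. So $\cL_\gamma$ and its adjoint have the same domain, which is independent of $\gamma$, and on it
\begin{equation}
\label{3.4}
\sum_k\big(\|\nabla\psi_k\|_{L^2}^2+k^2\|\psi_k\|_{L^2}^2\big)\le C_\gamma\big(\|\cL_\gamma\psi\|^2+\|\psi\|^2\big)\,.
\end{equation}
Moreover
\begin{equation}
\label{3.5}
Im\langle\cL_\gamma\psi,\psi\rangle=-Im\langle\cL_\gamma^*\psi,\psi\rangle=2\gamma\sum_kk\|\psi_k\|_{L^2}^2\ge2\gamma\|\psi\|^2\,.
\end{equation}
Hence $\cL_\gamma$ is invertible with $\|\cL_\gamma^{-1}\|\le(2\gamma)^{-1}$, and $\|K_\gamma\|\le(2\gamma)^{-1}\sup q$.

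Compactness follows from (\ref{3.4}), because multiplication by $q^{\frac12}$ is compact from $H^1$ to $L^2$. The difference $\cL_\gamma-\cL_{\gamma'}$ is multiplication by $(\gamma-\gamma')(\gamma+\gamma'+2ik)$, so continuity follows from (\ref{3.4}) and the resolvent identity. Finally $\cL_\gamma^*\psi=\overline{\cL_\gamma\overline\psi}$, which gives the symmetry.
\medskip

\noindent{\bf Claim 2:} There are $\kappa>0$ and $\gamma>0$ with $\|K_\gamma\|>1$.

Let $\varphi\ne0$ be in the domain of $\cL_\gamma$. Put $f=q^{\frac12}\varphi_1$ and $\psi=\cL_\gamma^{-1}\iota(q^{\frac12}f)$. Then $\langle K_\gamma f,f\rangle=\langle\psi,\cL_\gamma\psi\rangle$, so that (\ref{3.5}) gives $\|K_\gamma\|\|f\|^2\ge2\gamma\|\psi\|^2$. On the other hand
$$\|f\|^2=\langle\cL_\gamma\psi,\varphi\rangle\le\|\psi\|\,\|\cL_\gamma^*\varphi\|\,.$$
Together these yield
\begin{equation}
\label{3.6}
\|K_\gamma\|\ge\frac{2\gamma\int q|\varphi_1|^2dx}{\|\cL_\gamma^*\varphi\|^2}\,.
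\end{equation}

We place the test function far from the origin, where $B^\infty$ is close to a plane standing wave. Fix a small $\epsilon>0$. Let $R\to\infty$ through values with $R-\frac{(n-1)\pi}4\in\pi\mathbb Z$, and choose $\kappa^2=8\epsilon R^{n-1}/C_n$. Put $y=|e(x)|-R$, and
\begin{align*}
&z=x_3\,,&&x''=(x_4,\dots,x_n)\,,&&\mathbf v=1&&\mbox{in case (MKG),}\\
&z=|e'(x)|-R^{\frac14}\,,&&x''=(x_5,\dots,x_n)\,,&&\mathbf v=e'/|e'|&&\mbox{in case (YM).}
\end{align*}
For a fixed $C_0^\infty$-function $h(y,z,x'')$ and large $R$, the function $h\mathbf v$ is smooth and of type II. On its support we have $r=R+y+o(1)$ and $|e(x)|/r\to1$. Hence, uniformly on the support,
$$q=\epsilon(1-\cos2y)+o(1)\,,\qquad\Delta(h\mathbf v)=\big((\partial_y^2+\partial_z^2+\Delta_{x''})h+o(1)\big)\mathbf v\,,$$
where we used (\ref{2.3}). After integration over the angles the volume element is $(1+o(1))\,dy\,dz\,dx''$ times a constant depending on $R$, and this constant cancels in (\ref{3.6}). It therefore suffices to make the quotient in (\ref{3.6}) larger than $1$ for $q=\epsilon(1-\cos2y)$, the flat Laplacian and Lebesgue measure in $(y,z,x'')$.

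Let $\gamma=\epsilon/4$ and $\omega^2=1-2\epsilon$. Let $\zeta=\zeta_0(\epsilon^2y,\epsilon^2z,\epsilon^2x'')$ with a fixed real $\zeta_0\in C_0^\infty\setminus\{0\}$. We take
$$\varphi_1=\zeta\exp(i\omega z)\Big(1+\frac\epsilon2\cos2y\Big)\,,\qquad\varphi_3=\zeta\exp(i\omega z)\Big(\frac\epsilon8-\frac\epsilon4\cos2y\Big)\,,$$
and $\varphi_k=0$ for $k\ge5$. Derivatives of $\zeta$ contribute $O(\epsilon^2)\|\zeta\|$ in $L^2$. Up to errors of this size,
\begin{align*}
(\cL_\gamma^*\varphi)_1&=\zeta\exp(i\omega z)\Big(\omega^2-1-2i\gamma+2\epsilon(1-\cos2y)+4\cdot\frac\epsilon2\cos2y\Big)\\
&=-2i\gamma\,\zeta\exp(i\omega z)\,,\\
(\cL_\gamma^*\varphi)_3&=\zeta\exp(i\omega z)\Big((1-9)\frac\epsilon8-(5-9)\frac\epsilon4\cos2y+\epsilon(1-\cos2y)\Big)=0\,,\\
(\cL_\gamma^*\varphi)_5&=q\varphi_3=0\,,
\end{align*}
and the other components vanish. Thus $\|\cL_\gamma^*\varphi\|=(\frac\epsilon2+O(\epsilon^2))\|\zeta\|$. An integration by parts in $y$ gives $\int q|\varphi_1|^2=(\epsilon+O(\epsilon^2))\|\zeta\|^2$. So the quotient in (\ref{3.6}) equals $2+O(\epsilon)$. We fix first $\epsilon$ and then $R$, and the claim follows. From now on $\kappa$ is fixed.
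\medskip

\noindent{\bf Claim 3:} For some $\gamma>0$, equation (\ref{3.1}) has a solution $v\ne0$ with $v[\cdot]\in C^0(\R,\cH^1)$ and $v(t+2\pi)=\exp(2\pi\gamma)v(t)$.

By claims 1 and 2 there is $\gamma>0$ with $\|K_\gamma\|=1$. Regard $L^2$ as a real Hilbert space with inner product $Re\langle\cdot,\cdot\rangle$, and let $Jf=-K_\gamma\overline f$. By claim 1 this operator is compact and symmetric, and it has norm $1$. So $1$ or $-1$ is an eigenvalue. Since $J(if)=-iJf$, both are.

Let $Jf=f\ne0$ and $\psi=-\cL_\gamma^{-1}\iota(q^{\frac12}\overline f)$. Then $q^{\frac12}\psi_1=f$, so that $\psi$ is a nonzero solution of (\ref{3.3}). By (\ref{3.4}) the series (\ref{3.2}) defines a solution of (\ref{3.1}) with $v[\cdot]\in L^2_{loc}(\R,\cH^1)$. As $\Box v\in L^2_{loc}(\R,L^2)$, we obtain $v[\cdot]\in C^0(\R,\cH^1)$.
\medskip

We now pass from $W^\infty$ to $W^\Omega$. Let $T_\infty$ be the evolution operator of (\ref{3.1}) on $\cH^1$ from time $0$ to time $2\pi$. Let $T_\Omega$ be the evolution operator of (\ref{2.9}) from time $\Omega$ to time $\rho\Omega$, followed by $\cD_\rho$. Put $\lambda_0=\exp(2\pi\gamma)$ and $\lambda_1=\exp(3\pi\gamma/2)$.
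\medskip

\noindent{\bf Claim 4:} For large $\Omega$ the spectral radius of $T_\Omega$ is the modulus of an eigenvalue $\lambda$, and $|\lambda|\ge\lambda_1$.

We use the equivalent norm $(\|\nabla u_0\|_{L^2}^2+\gamma^2\|u_0\|_{L^2}^2+\|u_1\|_{L^2}^2)^{\frac12}$ on $\cH^1$. In this norm the free wave group satisfies $\|S(t)\|\le\exp(\gamma|t|/2)$. Write
$$T_\Omega=V_\Omega+C_\Omega\,,\quad V_\Omega=\cD_\rho S(\rho\Omega-\Omega)\,,\qquad T_\infty=V_\infty+C_\infty\,,\quad V_\infty=S(2\pi)\,.$$
The potentials are bounded on the time intervals concerned and decay at spatial infinity. By Duhamel's formula, Rellich's theorem and dominated convergence, $C_\Omega$ and $C_\infty$ map weakly convergent sequences to strongly convergent ones. So they are compact.

As $\Omega\to\infty$ we have $\rho\Omega-\Omega\to2\pi$, $\|\cD_\rho\|\to1$, and $\cD_\rho\to I$ strongly. Hence $V_\Omega\to V_\infty$ strongly, and
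$$\limsup_{\Omega\to\infty}\|V_\Omega\|\le\exp(\pi\gamma)<\lambda_1\,.$$
Part 3 of Lemma \ref{Lemma2} and Duhamel's formula show that
$$\|C_\Omega-\cD_\rho S(\rho\Omega-\Omega-2\pi)C_\infty\|\to0\,.$$
Strong convergence becomes norm convergence after composition with a compact operator on the right. Therefore $C_\Omega\to C_\infty$ in norm. For the same reason, expanding in a Neumann series, we find that
$$M_\Omega(\lambda):=I-(\lambda-V_\Omega)^{-1}C_\Omega\ \longrightarrow\ M_\infty(\lambda):=I-(\lambda-V_\infty)^{-1}C_\infty$$
in norm, uniformly for $|\lambda|\ge\lambda_1$.

We have $\lambda-T_\Omega=(\lambda-V_\Omega)M_\Omega(\lambda)$. By the analytic Fredholm theorem the spectrum of $T_\Omega$ in $\{|\lambda|\ge\lambda_1\}$ consists of finitely many eigenvalues, namely the points where $M_\Omega$ is not invertible. This also holds for $\Omega=\infty$, and by claim 3 one of those points is $\lambda_0$.

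Take a closed disk centered at $\lambda_0$ inside $\{|\lambda|>\lambda_1\}$, on whose boundary $M_\infty$ is invertible. Suppose that $M_\Omega$ were invertible on the whole disk for a sequence $\Omega\to\infty$. The inverses would be uniformly bounded on the boundary, and by the maximum principle also at $\lambda_0$. Then $M_\infty(\lambda_0)$ would be invertible, a contradiction. So for all large $\Omega$ the disk contains an eigenvalue of $T_\Omega$, and the claim follows.
\medskip

Define $\beta$ by $|\lambda|=\rho^\beta$. Then
\begin{equation}
\label{3.7}
\beta\ge\tfrac34\gamma\Omega\,.
\end{equation}
Let $\tilde w$ be the solution of (\ref{2.9}) for which $\tilde w[\Omega]$ is an eigenvector belonging to $\lambda$. By part 1 of Lemma \ref{Lemma2}, equation (\ref{2.9}) is invariant under $v\to\rho\,v(\rho t,\rho x)$. Consequently
\begin{equation}
\label{3.8}
\rho\,\tilde w(\rho t,\rho x)=\lambda\,\tilde w(t,x)\qquad(t>0)\,,
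\end{equation}
and $\|\tilde w[t]\|_{1,t}\lesssim t^\beta$. By the same invariance, the evolution from $t'$ to $t$ in the scale invariant norms is a power $T_\Omega^k$ with $\rho^k\le t/t'$, composed with two uniformly bounded operators. The spectral radius formula gives $\|T_\Omega^k\|\lesssim\rho^{k(\beta+1)}$, which proves (\ref{2.11}).
\medskip

\noindent{\bf Claim 5:} For large $\Omega$ the function $\tilde w$ is supported in $\{r\le t\}$.

Let
$$\mathcal I(t)=t^{4-n}\int_{r\ge t}\big(|\nabla_{t,x}\tilde w|^2+t^{-2}|\tilde w|^2\big)dx\,.$$
By part 2 of Lemma \ref{Lemma2} we have $W^\Omega\le C\kappa^2t^{-2}$ for $r\ge t$. The energy inequality outside the light cone and Gronwall's lemma give $\mathcal I(\rho t)\le\rho^{C'}\mathcal I(t)$, where $C'$ depends on $n$ and $\kappa$ but not on $\Omega$. On the other hand $\mathcal I(\rho t)=\rho^{2\beta}\mathcal I(t)$ by (\ref{3.8}). By (\ref{3.7}) we have $2\beta>C'$ for large $\Omega$, and then $\mathcal I=0$.
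\medskip

We fix $\Omega$ so large that claims 4 and 5 hold and $\beta>\beta_0$. By (\ref{3.8}) and claim 5, $\tilde w$ is not constant in time. After multiplying it by a complex number we may assume $Re\,\partial_t\tilde w(t_*)\ne0$ for some $t_*>0$. Let $w=Re\,\tilde w$. There are integers $k\to\infty$ with $(\lambda/|\lambda|)^k\to1$. Evaluating (\ref{3.8}) at the times $\rho^{-k}t_*$ we obtain $\ell>0$. This completes the proof of Prop. \ref{Prop.1}.

\section{Proof of Prop. \ref{Prop.2}}
Let $s_0=\frac{n-1}2=s_c+\frac12$. There is $b_0\ge1$, depending only on $n$, such that for $1\le\sigma\le s_0$ and $0<t'\le t\le1$ free waves satisfy
\begin{equation}
\label{4.1}
\|v[t]\|_{\sigma,t}\lesssim(t/t')^{b_0}\|v[t']\|_{\sigma,t'}\,,
\end{equation}
and such that $\cD_t^{-1}$ has norm $O(t^{-b_0})$ on $\cH^\sigma$. We take $\beta_0=b_0+1$. From now on constants may depend on $\kappa$ and $\Omega$.

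We consider real functions on $(0,1]\times\R^n$ which are supported in $\{r\le t\}$. For solutions, with $v[\cdot]\in C^0((0,1],\cH^\sigma)$, and for source terms we use the norms
$$\|v\|_{Y^\sigma_b}=\sup_{0<t\le1}t^{-b}\|v[t]\|_{\sigma,t}\,,\qquad\|f\|_{Z^\sigma_b}=\sup_{0<t\le1}t^{-b}\|t^3f(t,t\,\cdot)\|_{H^{\sigma-1}}\,.$$
{\bf Claim 1:} For $1\le\sigma\le s_0-\frac12$ and $b>0$ we have
\begin{equation}
\label{4.2}
\|W^\Omega v\|_{Z^{\sigma+\frac12}_b}\lesssim\|v\|_{Y^\sigma_b}\,.
\end{equation}
Moreover
\begin{equation}
\label{4.3}
\|B^\Omega v_1v_2\|_{Z^{s_0}_{2\beta}}\lesssim\prod_{i=1}^2\|v_i\|_{Y^{s_0}_\beta}\,,\qquad\|v_1v_2v_3\|_{Z^{s_0}_{2\beta}}\lesssim\prod_{i=1}^3\|v_i\|_{Y^{s_0}_\beta}\,.
\end{equation}

After rescaling at a fixed time $t$, all factors $v,v_i$ are supported in the unit ball. By parts 1 and 4 of Lemma \ref{Lemma2}, the function $tB^\Omega(t,t\,\cdot)$ agrees on $\{r<2\}$ with $t'A^0(t',t'\cdot)$ for some $t'\in[\rho^{-1},1]$. By (\ref{2.4}) the latter is bounded in $H^{s_0-1,p}$ for every $p\in[2,\infty)$. By the Leibniz rule so is its square.

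For $0\le\sigma'\le s_0-1$ the Leibniz rule and Sobolev's embedding give
$$\|fg\|_{H^{\sigma'}}\lesssim\|f\|_{H^{\sigma',2n}}\|g\|_{H^{\sigma',\frac{2n}{n-1}}}\lesssim\|f\|_{H^{s_0-1,2n}}\|g\|_{H^{\sigma'+\frac12}}\,.$$
With $\sigma'=\sigma-\frac12$ this proves (\ref{4.2}). For (\ref{4.3}) we take $\sigma'=s_0-1$ and use in addition
$$H^{s_0}\cdot H^{s_0}\subset H^{s_0-\frac12}\,,\qquad H^{s_0}\cdot H^{s_0-\frac12}\subset H^{s_0-1}\,.$$
{\bf Claim 2:} We have $w\in Y^{s_0}_\beta$. Let $\Box^{-1}$ and $(\Box+W^\Omega)^{-1}$ be defined by Duhamel's formula starting at $t=0$, the second one on functions of type II. Both are bounded from $Z^{s_0}_{2\beta}$ to $Y^{s_0}_{2\beta}$.

For $b>b_0$, (\ref{4.1}) gives
$$\|(\Box^{-1}f)[t]\|_{\sigma,t}\lesssim\int_0^t(t/t')^{b_0}\,t'^{\,b}\,\frac{dt'}{t'}\,\|f\|_{Z^\sigma_b}\lesssim t^b\|f\|_{Z^\sigma_b}\,.$$
So $\Box^{-1}$ maps $Z^\sigma_b$ to $Y^\sigma_b$. In the same way (\ref{2.11}) shows that $(\Box+W^\Omega)^{-1}$ maps $Z^1_{2\beta}$ to $Y^1_{2\beta}$, since $2\beta>\beta+1$. Supports and types are preserved.

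Now let $b>b_0$, and let $v\in Y^1_b$ solve $\Box v+W^\Omega v=f$ with $f\in Z^{s_0}_b$. By (\ref{4.1}) the free wave with data $v[t']$ at time $t'$ tends to zero as $t'\to0$. Hence $v=\Box^{-1}(f-W^\Omega v)$. By (\ref{4.2}), $v\in Y^\sigma_b$ implies $v\in Y^{\sigma+\frac12}_b$ as long as $\sigma\le s_0-\frac12$. After $n-3$ steps we arrive at
$$\|v\|_{Y^{s_0}_b}\lesssim\|v\|_{Y^1_b}+\|f\|_{Z^{s_0}_b}\,.$$
We apply this to $w$ with $b=\beta$ and $f=0$, and to $(\Box+W^\Omega)^{-1}f$ with $b=2\beta$.
\medskip

\noindent{\bf Claim 3:} For small $c\ge0$ there is a solution $(u^c,A^0+\alpha^c)$ of (\ref{2.1}) for $t\le1$ which has properties 1 and 2 on this interval, and $\|(u^c,\alpha^c)[1]\|_{\cH^{s_0}}\lesssim c$.

On $\{r\le t\le1\}$ we have $A^0=B^\Omega$. So we set $u=cw+v$ and solve
\begin{align*}
v&=-(\Box+W^\Omega)^{-1}\big((2B^\Omega\cdot\alpha+|\alpha|^2)\,u\big)\,,\\
\alpha&=-\Box^{-1}\big(|u|^2(B^\Omega+\alpha)\big)
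\end{align*}
for $v$ of type II and $\alpha$ of type I. The right hand sides have the same types, and they are at least quadratic in $(u,\alpha)$.

Consider the ball of radius $c^{\frac32}$ in $Y^{s_0}_{2\beta}\times Y^{s_0}_{2\beta}$. On it the $Y^{s_0}_\beta$-norms of $u$ and $\alpha$ are $O(c)$. By claim 2 and (\ref{4.3}), the map defined by the right hand sides has norm $O(c^2)$ and Lipschitz constant $O(c)$ on this ball. For small $c$ it has a fixed point, which defines $(u^c,\alpha^c)$.

Since $\|(u^c-cw)[t]\|_{1,t}=O(t^{2\beta})$, property 2 follows from (\ref{2.10}). Since $\beta>b_0+1$, we have $(u^c,\alpha^c)[t]\to0$ in $\cH^{s_0}$ as $t\to0$. For the same reason $|A^0+\alpha^c|u^c$ is bounded in $L^2$, and the nonlinear terms in (\ref{2.1}) are bounded in $H^{s_0-1}$. We may therefore extend $(u^c,\alpha^c)$ by zero to $t\le0$, and (\ref{2.1}) holds across $t=0$. Property 1 follows because $s_0\ge\max(1,s_c)$.
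\medskip

\noindent{\bf Claim 4:} For small $c$ this solution extends to all times with property 1, and $\Phi^c\in\cS([\delta,\infty))$ for every $\delta>0$.

For pairs supported in a fixed ball the $\cE$-norm is equivalent to the norm of $\cH^{\sigma_0+\frac12}$. Note that $\sigma_0+\frac12=s_c+\frac16\le s_0$. So by (\ref{2.6}) the free wave $\Psi$ with data $(u^c,\alpha^c)[1]$ at time $1$ is $O(c)$ in $\cS([1,\infty))$. By (\ref{2.8}) we can apply Lemma \ref{Lemma3} to $\Phi=(0,A^0)$ and $\Psi$. This gives the extension $(u^c,\alpha^c)=\Psi+\Xi$ for $t\ge1$.

The extension is supported in $\{r\le t\}$ and continuous with values in $\cE$, hence in $\cH^{s_c}$. As $\Phi^c\in L^3([1,\infty),L^6)$, the nonlinear terms are in $L^1([1,\infty),L^2)$, so it is also continuous in $\cH^1$. As $\Phi^c\in L^{n+1}([1,\infty)\times\R^n)$ and $n+1\ge4$, we have $|A^0+\alpha^c|u^c\in L^2_{loc}$. Finally $(u^c,\alpha^c)\in\cS([0,1])$ by (\ref{2.6}), because the nonlinear terms are bounded in $H^{s_0-1}$ on $[0,1]$. Together with (\ref{2.8}) this proves the claim.
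\medskip

\noindent{\bf Claim 5:} Property 3 holds.

Fix $\delta>0$, and let $\Psi_0$ be the free wave with data $\Phi^c[\delta]$ at time $\delta$. It is the sum of $(0,A^0)$ and a free wave with data in $\cE$. Therefore $\Psi_0\in\cS([\delta,\infty))$.

Let $j_\epsilon$ be a radial mollifier with compact support and put $\Psi_\epsilon=j_\epsilon*\Psi_0-\Psi_0$, where the convolution is in $x$. As $\epsilon\to0$, $\Psi_\epsilon$ tends to zero in $\cS([\delta,\infty))$, and in $C^0([\delta,T],\cH^s)$ for all $T$ and all $s<s_c$. By claim 4 and Lemma \ref{Lemma3} we obtain for small $\epsilon$ solutions
$$\Phi_{\delta,\epsilon}=\Phi^c+\Psi_\epsilon+\Xi_\epsilon\qquad\mbox{on }[\delta,\infty)\times\R^n$$
of the correct types. Their data $j_\epsilon*\Phi^c[\delta]$ are in $C_0^\infty$, so they are smooth. The corrections $\Xi_\epsilon$ tend to zero in $\cE$, uniformly in time, and on bounded time intervals they are supported in a fixed ball. Hence $\Phi_{\delta,\epsilon}\to\Phi^c$ in $C^0([\delta,T],\cH^s)$.

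Now let $\delta_k=1/k$, and choose $\epsilon_k$ such that $\Phi_{\delta_k,\epsilon_k}-\Phi^c$ has norm at most $1/k$ in $C^0([\delta_k,k],\cH^{s_c-1/k})$. The map $t\to\Phi^c[t]$ is uniformly continuous in $\cH^s$ on bounded intervals. So the translated solutions $\Phi_{\delta_k,\epsilon_k}(t+\delta_k)$ converge to $\Phi^c$ in $C^0([0,T],\cH^s)$ for all $T>0$ and $s<s_c$.

This proves Prop. \ref{Prop.2}, and with it Theorems \ref{Theorem1} and \ref{Theorem2} and Corollary \ref{Cor1}.

\begin{thebibliography}{999999}
\bibitem[ABC]{ABC} D. Albritton, E. Bru\'e and M. Colombo: {\sl Non-uniqueness of Leray solutions of the forced Navier-Stokes equations}. Annals Math. 196 (2022), 415-455
\bibitem[CJS]{CJS} F. Colombini, E. Jannelli and S. Spagnolo: {\sl Non-uniqueness in hyperbolic Cauchy problems}. Annals Math. 126 (1987), 495-524
\bibitem[CPR]{CPR} F. Colombini, V. Petkov and J. Rauch: {\sl Exponential growth for the wave equation with compact time-periodic positive potential}. Comm. Pure Appl. Math. 62 (2009), 565-582
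\bibitem[G]{G} P. Germain: {\sl Besov spaces and self-similar solutions for the wave-map equation}. Comm. PDE 33 (2008), 1571-1596
\bibitem[GV]{GV} J. Ginibre and G. Velo: {\sl Generalized Strichartz inequalities for the wave equation}. J. Funct. Anal. 133 (1995), 50-68
\bibitem[GO]{GO} L. Grafakos and S. Oh: {\sl The Kato-Ponce inequality}. Comm. PDE 39 (2014), 1128-1157
\bibitem[JS]{JS} H. Jia and V. \v Sver\'ak: {\sl Are the incompressible 3d Navier-Stokes equations locally ill-posed in the natural energy space?} J. Funct. Anal. 268 (2015), 3734-3766
\bibitem[KT]{KT} M. Keel and T. Tao: {\sl Endpoint Strichartz estimates}. Amer. J. Math. 120 (1998), 955-980
\bibitem[KM]{KM} S. Klainerman and M. Machedon: {\sl On the Maxwell-Klein-Gordon equation with finite energy}. Duke Math. J. 74 (1994), 19-44
\bibitem[KL]{KL} J. Krieger and J. L\"uhrmann: {\sl Concentration compactness for the critical Maxwell-Klein-Gordon equation}. Ann. PDE 1 (2015), Art. 5
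\bibitem[KST]{KST} J. Krieger, J. Sterbenz and D. Tataru: {\sl Global well-posedness for the Maxwell-Klein-Gordon equation in 4+1 dimensions: small energy}. Duke Math. J. 164 (2015), 973-1040
\bibitem[LS]{LS} H. Lindblad and C. D. Sogge: {\sl On existence and scattering with minimal regularity for semilinear wave equations}. J. Funct. Anal. 130 (1995), 357-426
\bibitem[MS]{MS} M. Machedon and J. Sterbenz: {\sl Almost optimal local well-posedness for the (3+1)-dimensional Maxwell-Klein-Gordon equations}. J. AMS 17 (2004), 297-359
\bibitem[MN]{MN} N. Masmoudi and K. Nakanishi: {\sl Uniqueness of finite energy solutions for Maxwell-Dirac and Maxwell-Klein-Gordon equations}. Comm. Math. Phys. 243 (2003), 123-136
\bibitem[OT]{OT} S.-J. Oh and D. Tataru: {\sl Global well-posedness and scattering of the (4+1)-dimensional Maxwell-Klein-Gordon equation}. Invent. Math. 205 (2016), 781-877
\bibitem[P]{P} H. Pecher: {\sl Unconditional global well-posedness in energy space for the Maxwell-Klein-Gordon system in temporal gauge}. arXiv:1504.00506
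\bibitem[P1]{P1} H. Pecher: {\sl Unconditional well-posedness below energy norm for the Maxwell-Klein-Gordon system}. arXiv:1710.11399
\bibitem[QZ]{QZ} P. Qu and M. Zhang: {\sl Sharp non-uniqueness of weak solutions to the semilinear wave equation}. Preprint arXiv:2609.15442
\bibitem[RT]{RT} I. Rodnianski and T. Tao: {\sl Global regularity for the Maxwell-Klein-Gordon equation with small critical Sobolev norm in high dimensions}. Comm. Math. Phys. 251 (2004), 377-426
\bibitem[ST]{ST} S. Selberg and A. Tesfahun: {\sl Finite-energy global well-posedness of the Maxwell-Klein-Gordon system in Lorenz gauge}. Comm. PDE 35 (2010), 1029-1057
\bibitem[W]{W} K. Widmayer: {\sl Non-uniqueness of weak solutions to the wave map problem}. arXiv:1310.4419
\end{thebibliography}
\end{document}
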